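\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts,amssymb}

\newtheorem{Th}{Theorem}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Co}[Th]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tG}{\widetilde G}
\newcommand{\tM}{\widetilde M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}

\title{Unitary Representations of Groups of Measure Preserving Homeomorphisms.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed manifold of dimension at least three and $G$ be the identity component of its group of volume preserving homeomorphisms. We describe all unitary representations of $G$ and of its universal cover when $\pi_1(M)$ is finite or, more generally, has Kazhdan's property (T). The irreducible representations of the cover correspond to those of the wreath products $\pi_1(M)\wr S_k$, $k\geqslant 0$. The condition on $\pi_1(M)$ is necessary for this description, and it is equivalent to property (T) of the cover.
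\end{abstract}

\section{Introduction.}
Let $M$ be a closed connected smooth manifold of dimension $n\geqslant 3$ and $\mu$ be a probability measure on $M$ with a smooth positive density. Let $G$ be the identity component of the group of $\mu$-preserving homeomorphisms of $M$, with the topology of uniform convergence. This is a locally contractible Polish group \cite{F}. Denote by $\tG$ its universal cover and put $\Gamma=\pi_1(M)$. Our aim is to find all representations of $G$ and $\tG$. Representations are always unitary and strongly continuous.

The starting point is the work of A. Dudko \cite{D} on the full group of the odometer and its dense subgroup $S(2^\infty)$. He proved that the non-regular indecomposable characters of $S(2^\infty)$ are the integer powers of the measure of the set of fixed points. Thus the corresponding factor representations describe the motion of finitely many points. Similar descriptions of characters were later found for other full groups \cite{DM1,DM2} and for unitary groups of II$_1$ factors \cite{EI}. One may ask whether this principle governs all representations, not only those of finite type, and whether it survives for continuous transformations of a connected space, which cannot be cut and pasted.

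Complete lists of representations are known for the group of all automorphisms of a Lebesgue space \cite{N}, for oligomorphic groups \cite{Ts} and for the group of measurable maps to the circle \cite{So}. For transformation groups of manifolds, representations in functions on configurations were constructed in \cite{K,VGG,GMS}, and special classes of representations were classified by R. Ismagilov, see \cite{Is}. To our knowledge, the representations of $G$ were not classified for any $M$.

\begin{Def}
A subset $\Omega$ of a topological group is a {\it Kazhdan set} if there is $\kappa>0$ such that $\sup_{g\in\Omega}\|\pi(g)\xi-\xi\|\geqslant\kappa\|\xi\|$ for every vector $\xi$ of every representation $\pi$ without nonzero fixed vectors. A group has {\it property} (T) if it has a compact Kazhdan set.
\end{Def}

Put $\Gamma_k=\Gamma\wr S_k=\Gamma^k\rtimes S_k$, with $\Gamma_0$ trivial. In Section \ref{sec constr} we attach to each representation $\rho$ of $\Gamma_k$ a representation $\pi_\rho$ of $\tG$, acting on functions of $k$ points. Our main results are the following.

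\begin{Th}\label{main}
Let $\Gamma$ have property (T); for example, let $\Gamma$ be finite. Then every representation of $\tG$ is isomorphic to $\bigoplus_{k\geqslant 0}\pi_{\rho_k}$ for some representations $\rho_k$ of $\Gamma_k$, possibly zero. If $\rho$ and $\rho'$ are representations of $\Gamma_k$ and $\Gamma_{k'}$, then the intertwiners of $\pi_\rho$ and $\pi_{\rho'}$ are zero for $k\neq k'$, and are exactly those induced by the intertwiners of $\rho$ and $\rho'$ for $k=k'$. In particular, the unitary dual of $\tG$ is the disjoint union of the unitary duals of the groups $\Gamma_k$.
\end{Th}

\begin{Th}\label{main T}
The following conditions are equivalent:
\begin{itemize}
\item[1)] $\pi_1(M)$ has property (T);
\item[2)] every representation of $\tG$ is a direct sum of representations $\pi_\rho$;
\item[3)] $\tG$ has property (T);
\item[4)] $\tG$ has a finite Kazhdan set.
\end{itemize}
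\end{Th}

\begin{Co}\label{main sc}
Let $M$ be simply connected. Then every representation of $G$ is a direct sum of irreducible ones and extends continuously to the group of all automorphisms of the measure space $(M,\mu)$. The irreducible representations are the Schur functors of $L^2_0(M,\mu)$, one for each Young diagram.
\end{Co}

Here $L^2_0$ is the space of functions with zero mean. For surfaces the description fails already on the sphere (Remark \ref{surfaces}). We do not classify the additional representations that appear for surfaces, or for $\Gamma$ without property (T).

As in \cite{D}, which follows the approach of Olshanski and Okounkov \cite{Ok}, we work with projections attached to subsets of the space. The main new step is to show that homeomorphisms of a box which are small in measure, but not uniformly small, act almost trivially. This gives operators for discontinuous transformations. We assemble them into a representation of the wreath product of $\Gamma$ with an analog of $S(2^\infty)$, and then count the points. The geometric part is placed in the appendix. It uses an idea of A. Fathi \cite{F}: in dimension at least three a ball can be replaced by small balls joined by thin arcs. The assembling is close to the Coxeter covers of \cite{RTV}. Free subgroups were used to produce finite Kazhdan sets in \cite{Be,Ib}; see \cite{P} for a survey of property (T) for large groups.

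We rely on the following known results. Lebesgue measure is denoted by $\lambda$, and $\Aut(Y)$ is the group of automorphisms of a measure space $Y$, with the topology of convergence in measure.
\begin{itemize}
\item[(A)] On a compact connected manifold, two nonatomic measures of the same finite mass, with full support and null boundary, differ by a homeomorphism fixing the boundary pointwise \cite{OU,AP}.
\item[(B)] The measure preserving homeomorphisms of a cube that fix its boundary are dense in the group of its automorphisms \cite{AP}.
\item[(C)] There is a continuous surjection $p$ of $X=[0,1]^n$ onto $M$, injective on the interior, which is an isomorphism of measure spaces $(X,\lambda)\to(M,\mu)$ \cite{AP}.
\item[(D)] If $H_1(M,\mathbb R)=0$, then $G$ is generated by its elements supported in the members of any given open cover. For a measure as in (A), every orientation preserving and measure preserving homeomorphism of $S^2$ is isotopic to the identity through such homeomorphisms \cite{F}.
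\item[(E)] Every representation of $\Aut(X)$ is a direct sum of irreducible ones, and these are the Schur functors of $L^2_0(X)$ \cite[VIII.4]{N}.
\item[(F)] A central extension of a discrete group with property (T) has property (T), provided the extension has finite abelianization. A countable group without property (T) has an affine isometric action on a Hilbert space without fixed points \cite[1.7.11, 2.12.4]{BHV}.
\end{itemize}

\section{Construction of representations.}\label{sec constr}
Fix a Riemannian metric on $M$ and lift it to the universal cover $\tM$. Let $\Gamma$ act on $\tM$ on the right. The group $\tG$ acts on $\tM$ and commutes with $\Gamma$. The group $\Gamma_k$ acts on $\tM^k$ on the right.

Let $\rho$ be a representation of $\Gamma_k$ in a space $\cK_\rho$, $k\geqslant1$. Let $E$ be the projection onto the vectors fixed by the first factor of $\Gamma^k$. Denote by $\cH_\rho$ the space of measurable functions $F:\tM^k\to\cK_\rho$ such that $F(x\gamma)=\rho(\gamma)^{-1}F(x)$ for $\gamma\in\Gamma_k$, $\int_{M^k}\|F\|^2<\infty$, and
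\begin{equation}\label{mean}
\int_M EF(x_1,x_2,\ldots,x_k)\,d\mu(x_1)=0\quad\text{for almost all }x_2,\ldots,x_k.
\end{equation}
By symmetry, the analog of (\ref{mean}) holds in each variable. Put
$$(\pi_\rho(g)F)(x_1,\ldots,x_k)=F(g^{-1}x_1,\ldots,g^{-1}x_k).$$
This is a representation of $\tG$. The same formula makes sense for any measure preserving automorphism $g$ of $\tM$ commuting with $\Gamma$. For $k=0$ let $\pi_\rho$ be the trivial representation in $\cK_\rho$.

The kernel of $\tG\to G$ acts on $\tM$ through a central subgroup $Z$ of $\Gamma$. So $\pi_\rho$ is a representation of $G$ exactly when $\rho(z,\ldots,z)=I$ for all $z\in Z$. If $\Gamma$ is trivial, then $\cH_\rho=(L^2_0(M)^{\otimes k}\otimes\cK_\rho)^{S_k}$. Thus Corollary \ref{main sc} follows from Theorem \ref{main}.

\section{System of orthogonal projections.}
A {\it box} is a product of $n$ closed intervals. For a box $R$ let $G(R)$ be the group of measure preserving homeomorphisms of $R$ fixing the boundary pointwise, with the topology of uniform convergence. Its elements are extended by the identity outside $R$. By the Alexander trick, $G(R)$ is contractible and locally contractible. A sequence in $G(R)$ is {\it null} if it tends to the identity in measure. For $R=[a,b]\times R'$ put $R[s,t]=[s,t]\times R'$. Any coordinate may play the role of the first one.

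The next two statements are proved in the appendix.

\begin{Prop}\label{split}
Let $R=[a,b]\times R'$, $a<t<b$, and let $(g_j)$ be a null sequence in $G(R)$. Then there are numbers $\eta_j\to0$ such that, for large $j$, the sequence $(g_j)$ is a product of ten null sequences, each of which lies in $G(R[a,t])$, in $G(R[t,b])$, or in the groups $G(R[t-\eta_j,t+\eta_j])$.
\end{Prop}

\begin{Prop}\label{bounded}
For any box $R$ and $\delta>0$ there are boxes $R_1,\ldots,R_l\subset R$ of diameter at most $\delta$ and a number $r$ such that every element of $G(R)$ is a product of $r$ elements of $\bigcup_iG(R_i)$.
\end{Prop}

Let $R=[a,b]\times R'$ lie in the interior of a box $R^*$, and let $\pi$ be a representation of $G(R^*)$. For a box $B\subset R^*$ let $P^B$ be the projection onto the vectors fixed by $G(B)$. These projections commute for boxes with disjoint interiors. If all elements of a group move a vector $\xi$ by at most $\eps$, then so does the projection onto its fixed vectors, since the projection of $\xi$ lies in the closed convex hull of the orbit.

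\begin{Lm}\label{thin}
Let $a<t<b$. For every vector $\xi$,
$$\lim_{\eta\to0}\ \sup\{\|\pi(g)\xi-\xi\|:g\in G(R[t-\eta,t+\eta])\}=0.$$
\end{Lm}
\begin{proof}
Given $\eps>0$, choose $\delta$ such that $\|\pi(g)\xi-\xi\|\leqslant\eps$ whenever $g$ moves all points by at most $2\delta$. Apply Proposition \ref{bounded} to $[-1,1]\times R'$ and rescale the first coordinate. We get boxes $R_1',\ldots,R_l'\subset R'$ of diameter at most $\delta$ and a number $r$, independent of $\eta$, such that every element of $G(R[t-\eta,t+\eta])$ is a product of $r$ elements of the groups $G(B_i^\eta)$, where $B_i^\eta=[t-\eta,t+\eta]\times R_i'$. As $\eta\to0$, the projections $P^{B_i^\eta}$ increase to projections $P_i$. We claim that
\begin{equation}\label{words}
\|P_{i_1}\cdots P_{i_m}\xi-\xi\|\leqslant\eps\quad\text{for all }m\text{ and }i_1,\ldots,i_m.
\end{equation}

Let $\tau_s\in G(R^*)$ be the flow of a divergence free vector field, compactly supported in the interior of $R^*$ and equal to $\partial/\partial x_1$ near $R$. Take distinct small numbers $s_1,\ldots,s_m$. For small $\eta$ the boxes $\tau_{s_u}(B^\eta_{i_u})$, $u=1,\ldots,m$, are disjoint and have diameter at most $2\delta$. The product of their groups therefore moves $\xi$ by at most $\eps$. So does the projection
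$$\prod_{u=1}^m\pi(\tau_{s_u})P^{B^\eta_{i_u}}\pi(\tau_{s_u})^{-1}.$$
Let first $\eta\to0$ and then $s_1,\ldots,s_m\to0$. Both limits are strong, and we obtain (\ref{words}).

By (\ref{words}), the vector $\xi'=\lim_m\left(\frac1l\sum_iP_i\right)^m\xi$ is within $\eps$ of $\xi$. It is fixed by every $P_i$, so $P^{B_i^\eta}\xi'\to\xi'$. Hence the elements of $G(B_i^\eta)$ move $\xi'$ by $o(1)$, uniformly, as $\eta\to0$. The same is true for products of $r$ of them. Thus the upper limit in the lemma is at most $2\eps$.
\end{proof}

\begin{Th}\label{local}
The restriction of $\pi$ to $G(R)$ extends uniquely to a representation of $\Aut(R)$.
\end{Th}
\begin{proof}
By (B) it is enough to show that $\pi(g_j)\xi\to\xi$ for every null sequence $(g_j)$ in $G(R)$ and every $\xi$. Cut $R$ into boxes $B$ by finitely many coordinate hyperplanes. If the boxes are small, the vector $\xi'=\prod_BP^B\xi$ is as close to $\xi$ as we wish. Apply Proposition \ref{split} to the hyperplanes one after another. This writes $(g_j)$ as a product of a bounded number of sequences, each lying either in one of the groups $G(B)$ or in the groups of shrinking slabs around one of the hyperplanes. The former fix $\xi'$. The latter tend to $I$ by Lemma \ref{thin}. Hence $\pi(g_j)\xi'\to\xi'$.
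\end{proof}

\begin{Rem}\label{surfaces}
The theorem is false for $n=2$. Take the anyon representation \cite{GMS} on sections of a flat line bundle over the space of $k$-point configurations, where a half twist of two points has holonomy $e^{i\theta}\neq\pm1$. On the sphere one can take $k=3$, $\theta=\pi/2$. Dehn twists in shrinking annuli around a circle form a null sequence. But on configurations with exactly two points inside the circle their operators tend to multiplication by $e^{\pm2i\theta}$.
\end{Rem}

\section{Passage to a wreath product.}
In this section $\Gamma$ has property (T) and $\pi$ is a representation of $\tG$ in a space $\cH$.

A {\it box in} $M$ is the image $D$ of a box under a measure preserving embedding defined on a larger box. Every point is interior to arbitrarily small boxes. The homomorphism $G(D)\to G$ lifts canonically to $\tG$, so Theorem \ref{local} gives a representation of $\Aut(D)$.

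Fix $\eps>0$ such that every open ball $U\subset M$ of radius at most $3\eps$ lies in a box and lifts isometrically to $\tM$. Let $\Pi_U$ be the restriction to $\Aut(U)$ of the representation given by such a box. Since $U$ is connected, the groups $G(D)$, $D\subset U$, generate a dense subgroup of $\Aut(U)$. Therefore $\Pi_U$ does not depend on the box, the representations $\Pi_U$ are compatible with inclusions, and they commute for disjoint balls. We let $\Aut(U)$ act on $\tM$, preserving each lift of $U$.

Put $q=2|\Gamma/[\Gamma,\Gamma]|$. The {\it cubes of level} $j$ are obtained by dividing $X$ into $q^{nj}$ equal cubes. The permutations of cubes by translations, over all levels, form a dense subgroup $S(q^\infty)$ of $\Aut(X)$. Lift the map $p$ from (C) to $\tilde p:X\to\tM$. A {\it cell} over a cube $a$ is a set $\tilde p(a)\gamma$, $\gamma\in\Gamma$. Cells of one level are {\it independent} if they lie over different cubes. Each cell $c$ is parametrized by $X$. For a cube $\alpha$ let $c^\alpha\subset c$ be the corresponding subcell, and define $a^\alpha$ in the same way.

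The permutations of the cells of level $j$ commuting with $\Gamma$ form a group $W_j=\Gamma\wr S_{q^{nj}}$ of automorphisms of $\tM$. Put $W=\bigcup_jW_j$; this group contains $S(q^\infty)$. For independent cells $c,c'$ let the {\it swap} $s(c,c')\in W$ exchange $c\gamma$ and $c'\gamma$ for all $\gamma$. Call it {\it local} if $\diam(c\cup c')<\eps$. A local swap $s$ lies in some $\Aut(U)$, and we write $\Pi_{loc}(s)=\Pi_U(s)$. Two balls of radius $\eps$ either are disjoint or lie in one ball of radius $3\eps$. So the operators of local swaps with disjoint supports commute.

\begin{Lm}\label{swaps}
One can assign to each swap $s(c,c')$ a unitary involution $V(c,c')$ so that:
\begin{itemize}
\item[1)] $V(c,c')=\Pi_{loc}(s(c,c'))$ for local swaps;
\item[2)] $V(c,c')=\prod_\alpha V(c^\alpha,c'^\alpha)$, where $\alpha$ runs over the cubes of any one level;
\item[3)] $V(c,c')V(d,d')V(c,c')=V(sd,sd')$ for cells of one level, where $s=s(c,c')$;
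\item[4)] for a finite union of cubes $C$, the operator $V_C(c,c')=\prod_{\alpha\subset C}V(c^\alpha,c'^\alpha)$ tends to $I$ as $\lambda(C)\to0$.
\end{itemize}
\end{Lm}
\begin{proof}
A {\it chain} is a sequence $\mathbf c=(c_0,\ldots,c_r)$ of pairwise independent cells with $\diam(c_{i-1}\cup c_i)<\eps$. The operators $\Pi_{loc}(s(c_{i-1},c_i))$ satisfy the Coxeter relations of $S_{r+1}$, because three consecutive cells lie in one ball of radius $2\eps$. Let $V(\mathbf c)$ be the image of the transposition $(0,r)$. Clearly $V(\mathbf c)=\prod_\alpha V(\mathbf c^\alpha)$. If a chain is obtained from $\mathbf c$ by inserting a cell $d$ between $c_i$ and $c_{i+1}$, it gives the same operator. Indeed, the relation $s(c_i,c_{i+1})=s(c_i,d)s(d,c_{i+1})s(c_i,d)$ holds in a single group $\Aut(U)$.

We claim that chains $\mathbf c$ and $\mathbf d$ with the same ends give the same operator. A point $y\in X$ determines a point in every cell, and so two sequences of points with steps less than $\eps$. Since $\tM$ is simply connected, they are related by finitely many insertions and deletions which keep the steps less than $\eps$. The same intermediate points serve for all parameters close to $y$. By compactness, finitely many such sequences of moves serve for all $y$. Now let $\alpha$ be of a deep level. Near any point there are then as many independent cells as we need. By insertions and deletions, replace the interior cells of $\mathbf c^\alpha$ and $\mathbf d^\alpha$ by nearby cells, all mutually independent. Then perform the moves, inserting each time a cell near the prescribed point and independent of all other cells in use. This shows $V(\mathbf c^\alpha)=V(\mathbf d^\alpha)$, and the claim follows.

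Thus $V(c,c')$ is defined whenever $c,c'$ are joined by a chain, and it satisfies 1) and 2). It satisfies 4) as well, since $V_C(c,c')$ is a fixed word in operators $\Pi_U(\sigma)$, where the supports of the elements $\sigma$ have measure at most $2\lambda(C)$.

Call a swap or a chain {\it short} if its steps have diameter less than $\eps/3$. If a swap $t$ and a chain $\mathbf d$ of the same level are short, then $t\mathbf d$ is a chain, and conjugation by $\Pi_{loc}(t)$ takes $V(\mathbf d)$ to $V(t\mathbf d)$. This is checked for each step of $\mathbf d$ separately, either in one ball or in two disjoint balls. Given a bound on the distance, at all deep levels any two independent cells are joined by a short chain of bounded length. So $V(c,c')$ is a word of bounded length in short swaps, and the same word in $W$ equals $s(c,c')$. Conjugating $V(d,d')$ by its letters one at a time, we obtain 3) for pairs at bounded distance and all deep levels.

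In particular, for any independent $c,c'$ and a deep level of $\alpha$, the operators $V(c^\alpha,c'^\alpha)$ are defined and commute. Define $V(c,c')$ as their product. It does not depend on the level, and 1)--4) follow by taking products.
\end{proof}

For a finite union of cubes $B$ and $\gamma\in\Gamma$, let $\gamma^B\in W$ send $\tilde p(x)$ to $\tilde p(x)\gamma$ for $x\in B$ and fix $\tilde p(x)$ for $x\notin B$.

\begin{Prop}\label{wreath}
There is a unique representation $\Pi$ of the discrete group $W$ which agrees with $\Pi_{loc}$ on local swaps. It has the following properties:
\begin{itemize}
\item[1)] $\Pi(W)$ and $\pi(\tG)$ generate the same von Neumann algebra;
\item[2)] the restriction of $\Pi$ to $S(q^\infty)$ extends to a representation of $\Aut(X)$;
\item[3)] $\Pi(\gamma^B)\to I$ as $\lambda(B)\to0$, for every $\gamma\in\Gamma$.
\end{itemize}
\end{Prop}
\begin{proof}
Let $j\geqslant1$. The swaps of level $j$ generate the subgroup $W_j^0\subset W_j$ of those elements for which the product of the $\Gamma$-coordinates lies in $[\Gamma,\Gamma]$. It has finite index, and so has property (T). By the choice of $q$ we have $W_{j-1}\subset W_j^0$. Hence $W$ is generated by swaps, and so by local swaps. This gives the uniqueness.

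Let $\Lambda$ be the abstract group with a generator $[s]$ for each swap of level $j$ and with relations $[s]^2=1$, $[s][t][s]=[sts]$. The kernel of $\Lambda\to W_j^0$ is central, since conjugation of a generator by a word depends only on the image of the word. All generators are conjugate, so the abelianization has order at most two. By (F), $\Lambda$ has property (T).

By Lemma \ref{swaps}, the operators $V_C$ define a representation $\Pi_C$ of $\Lambda$. Let $z$ lie in the kernel of $\Lambda\to W_j^0$. We have $\Pi_X(z)=\prod_\alpha\Pi_\alpha(z)$, where $\alpha$ runs over the cubes of level $i$. By item 3) of that lemma, $\Pi_\alpha(z)$ commutes with all operators $V$ of level $j+i$, and the representations $\Pi_\alpha$ are conjugate by products of these operators. So $\Pi_\alpha(z)$ does not depend on $\alpha$. Consequently, a vector fixed by one group $\Pi_\alpha(\Lambda)$ is fixed by $\Pi_X(z)$. By item 4) and property (T), any vector is a limit of such vectors as $i\to\infty$. Hence $\Pi_X(z)=I$. We obtain representations of the groups $W_j^0$. They are compatible by item 2), and they define $\Pi$.

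1) The operators of local swaps lie in the strong closure of $\pi(\tG)$. Conversely, if $U$ is a ball of diameter less than $\eps$, the swaps of cells inside a lift of $U$ generate a dense subgroup of $\Aut(U)$. So the closure of $\Pi(W)$ contains $\pi(G(D))$ for all small boxes $D$. Since $H_1(M,\mathbb R)=0$, by (D) the closed subgroup of $\tG$ generated by these $G(D)$ maps onto $G$. It therefore has countable index. By Baire's theorem it is open, and so it equals $\tG$.

2) Let $K_j\subset S(q^\infty)$ be the group preserving each cube of level $j$. Fix a finite cover of $M$ by balls $U$ of radius $\eps/2$. For large $j$, each element of $K_j$ is a product of elements of the groups $\Aut(U)$, one for each ball, on which $\Pi=\Pi_U$ and which move points by $o(1)$. Hence $K_j$ moves any given vector by $o(1)$, and the vectors fixed by some $K_j$ are dense.

Let $\xi$ be fixed by $K_j$, with $j$ large, and let $\sigma_i\to1$ in $S(q^\infty)$. Multiplying $\sigma_i$ by an element of $K_j$, we may assume that the measure of its support tends to zero. Conjugating by an element of $K_j$, we may assume that the support lies in $\bigcup_aa^\beta$, where $a$ runs over the cubes of level $j$ and $\beta$ is a fixed cube of level $j$. Neither operation changes $\|\Pi(\sigma_i)\xi-\xi\|$. A fixed $\tau\in S(q^\infty)$ maps this union onto a single cube of level $j$. There $\Pi$ agrees with some $\Pi_U$, so $\Pi(\tau\sigma_i\tau^{-1})\to I$. Thus $\Pi$ is continuous on $S(q^\infty)$, and it extends to $\Aut(X)$.

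3) The element $\gamma^X$ is a word in swaps of level $1$. By item 4) of Lemma \ref{swaps}, $\Pi(\gamma^{B'})\to I$ as $\lambda(B)\to0$, where $B'$ is the union of the copies of $B$ in all cubes of level $1$. Since $\lambda(B')=\lambda(B)$, the element $\gamma^B$ is conjugate to $\gamma^{B'}$ by an element of $S(q^\infty)$ supported in $B\cup B'$. It remains to use 2).
\end{proof}

Applying 1) to a direct sum, we see that two representations of $\tG$ have the same intertwiners as the corresponding representations of $W$. For $\pi=\pi_\rho$ the representation $\Pi$ is the natural action of $W$ on $\cH_\rho$.

\section{The proof of the classification theorems.}
We keep the assumptions of the previous section until Theorem \ref{main} is proved. Let $\cH_k$ be the space of vectors $\xi$ such that
$$(I-\Pi(s_0))\cdots(I-\Pi(s_k))\xi=0$$
for any $k+1$ swaps with disjoint supports. Put $\cH_{-1}=0$. A swap is a product of commuting swaps of any deeper level, so it suffices to test swaps of one deep level at a time. Hence $\cH_k$ is invariant under $W$, and therefore under $\tG$.

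\begin{Prop}\label{finite}
The union of the spaces $\cH_k$ is dense in $\cH$.
\end{Prop}
\begin{proof}
For a cube $a$ let $Q_a$ be the projection onto the vectors fixed by all $\gamma^a$, $\gamma\in\Gamma$. Put $h_j=\sum_a(I-Q_a)$, the sum over the cubes of level $j$. The operator $h_j$ commutes with $\Pi(W_j)$. Since $Q_a\geqslant\prod_\alpha Q_{a^\alpha}$, the operators $h_j$ commute and increase. Let $E_l$ be the projection onto the subspace where $h_j\leqslant l$ for all $j$. It commutes with $\Pi(W)$.

We claim that $E_l\to I$. Let $\Sigma$ be a finite symmetric generating set of $\Gamma$, and let $T_a$ be the average of $\Pi(\gamma^a)$ over $\gamma\in\Sigma$. By property (T) there is $\kappa\in(0,1)$ such that $T_a\leqslant1-\kappa$ on the kernel of $Q_a$. Let $0<\delta\leqslant1/2$. Choose a random $f\in\Gamma^{q^{nj}}\subset W_j$ with independent coordinates, each equal to $1$ with probability $1-\delta$ and uniform on $\Sigma$ otherwise. Then
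$$\mathbb E\,\Pi(f)=\prod_a(1-\delta+\delta T_a)\leqslant(1-\delta\kappa)^{h_j}.$$
On the other hand, $f=\prod_{\gamma\in\Sigma}\gamma^{B_\gamma}$ with $\mathbb E\sum_\gamma\lambda(B_\gamma)=\delta$. Fix a unit vector $\xi$. By item 3) of Proposition \ref{wreath} and Markov's inequality, there is $\delta$ such that $((1-\delta\kappa)^{h_j}\xi,\xi)\geqslant1/2$ for all $j$. So $\xi$ is not orthogonal to the ranges of all $E_l$. This proves the claim.

By (E), the space $E_l\cH$ is a direct sum of $\Aut(X)$-invariant subspaces, each embedding in some $L^2(X^k)$. Let $\xi$ lie in one of them. A point of $X^k$ misses at least one of any $k+1$ disjoint sets. So $\xi$ is annihilated by $\prod(I-\Pi(s))$ for any $k+1$ disjoint swaps $s$ from $S(q^\infty)$.

We show that $\xi\in\cH_{k+l}$. Let $s_0,\ldots,s_{k+l}$ be disjoint swaps of level $j$. Let $s_i$ lie over the cubes $a_i,b_i$, and let $s_i^0\in S(q^\infty)$ exchange these cubes. The projections $Q_i=Q_{a_i}Q_{b_i}$ commute with the operators of all these swaps, and $\Pi(s_i)Q_i=\Pi(s_i^0)Q_i$. Decompose $\xi$ into joint eigenvectors of the $Q_i$. Since $h_j\leqslant l$ on $E_l\cH$, on each nonzero component at least $k+1$ of the $Q_i$ are equal to $1$. For these indices we may replace $s_i$ by $s_i^0$. Hence $\prod_i(I-\Pi(s_i))$ annihilates each component.
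\end{proof}

Thus $\cH=\bigoplus_k(\cH_k\ominus\cH_{k-1})$, and $\tG$ acts trivially on $\cH_0$. Say that $\pi$ has {\it degree} $k$ if $\cH_k=\cH$ and $\cH_{k-1}=0$.

Let $k\geqslant1$ and $\cH_k=\cH$. Fix distinct cubes $A_1,\ldots,A_k$ of one level $j_0$. The group $\cA=\prod_i\Aut(A_i)$ acts irreducibly on $L=\bigotimes_iL^2_0(A_i)$. Let $\cK$ be the space of $\cA$-intertwiners $e:L\to\cH$, with the inner product given by $(ev,e'v')=(v,v')(e,e')$. The elements of $W_{j_0}$ supported over $\bigcup_iA_i$ form a copy of $\Gamma_k$. It normalizes $\cA$, and its element $\gamma$ induces a permutation $\bar\gamma$ of the factors of $L$. The formula $\rho(\gamma)e=\Pi(\gamma)\,e\,\bar\gamma^{-1}$ defines a representation $\rho$ of $\Gamma_k$ in $\cK$.

\begin{Prop}\label{determined}
A representation of degree $k$ is determined by $\rho$ up to isomorphism. An intertwiner of two representations of degree $k$ is determined by the map it induces on the spaces $\cK$.
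\end{Prop}
\begin{proof}
A {\it frame} is a sequence $\mathbf c=(c_1,c_1';\ldots;c_k,c_k')$ of independent cells of one level $j>j_0$. The group $W_j$ acts transitively on these frames. A frame is {\it standard} if $c_i$ and $c_i'$ are subcells of $\tilde p(A_i)$. For a standard frame put $v_{\mathbf c}=\bigotimes_i(1_{c_i}-1_{c_i'})\in L$, and define
$$[w\mathbf c,e]=\Pi(w)\,e(v_{\mathbf c}),\qquad w\in W_j,\ e\in\cK.$$
Let us check that this depends only on $w\mathbf c$ and $e$. Any two standard frames differ by an element of $\cA\cap W_j$. So it is enough to show that $e(v_{\mathbf c})$ is fixed by each $w\in W_j$ that fixes the cells of $\mathbf c$. Such $w$ is a product of swaps of level $j+1$ disjoint from $\mathbf c$. The $k$ swaps $s(c_i,c_i')$ act on $e(v_{\mathbf c})$ by $-1$. Since $\cH_k=\cH$, every swap disjoint from them fixes this vector.

The following rules hold for standard frames, and so for all frames.
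\begin{itemize}
\item[a)] $[\mathbf c,e]$ is the sum of the vectors obtained by replacing each pair $(c_i,c_i')$ by $(c_i^{\alpha_i},c_i'^{\alpha_i})$, over all cubes $\alpha_1,\ldots,\alpha_k$ of one level.
\item[b)] $[\ldots c_i,c_i'\ldots,e]=[\ldots c_i,u\ldots,e]-[\ldots c_i',u\ldots,e]$ for any cell $u$ independent of the cells of $\mathbf c$.
\item[c)] Permuting the pairs of $\mathbf c$, or moving one pair by a deck transformation, has the same effect as applying the corresponding operator of $\rho(\Gamma_k)$ to $e$.
\end{itemize}

We compute the inner product of two vectors $[\mathbf c,e]$ and $[\mathbf d,e']$. By a) we may assume that the frames have the same deep level $j$. By b) we may assume that their pairs are $(c_i,u_i)$ and $(d_i,u_i')$, where the $2k$ cells $u_i,u_i'$ are independent of each other and of all the remaining cells. If some $c_i$ is independent of all $d_1,\ldots,d_k$, then $s(c_i,u_i)$ acts by $-1$ on the first vector and fixes the second, so the inner product is zero. Otherwise, by c), we may assume that $d_i=c_i$ for all $i$. Then one element of $W_j$ makes both frames standard, and the inner product equals $q^{-njk}(e,e')$. So all these inner products are determined by $\rho$. The action of $W$ on the vectors $[\mathbf c,e]$ is determined as well, by their definition and a).

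It remains to show that these vectors span $\cH$. Their orthogonal complement $\cH'$ is $W$-invariant and contains no copy of $L$. Suppose that $\cH'\neq0$. Since $\cH_{k-1}=0$, some $k$ disjoint swaps act by $-1$ on a nonzero vector of $\cH'$. We may assume that they come from a standard frame. By (E), as a representation of $\cA$, the space $\cH'$ is a direct sum of tensor products of Schur functors, of some degrees $m_1,\ldots,m_k$. Our vector shows that in some summand all $m_i\geqslant1$.

A Schur functor of degree $m$ contains a nonzero vector on which $m$ disjoint swaps act by $-1$. Namely, apply its projection to a tensor product of $m$ functions $1_c-1_{c'}$ with disjoint supports. Hence $\sum_im_i\leqslant k$. So all $m_i=1$ and the summand is $L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{finite} and \ref{determined}, it suffices to show that $\pi_\rho$ has degree $k$ and that the construction above, applied to $\pi_\rho$, returns $\rho$. Indeed, intertwiners preserve the degree, and every intertwiner of $\rho$ and $\rho'$ induces one of $\pi_\rho$ and $\pi_{\rho'}$.

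A point of $M^k$ misses one of any $k+1$ disjoint sets, so $(\cH_\rho)_k=\cH_\rho$. If the swaps of a standard frame act on $F$ by $-1$, then $F$ is supported on the $\Gamma_k$-orbit of $\prod_i\tilde p(A_i)$. Functions with this support are identified with elements of $L^2(\prod_iA_i)\otimes\cK_\rho$. So the $L$-isotypic part of $\cH_\rho$ is $L\otimes\cK_\rho$. Thus $\cK=\cK_\rho$, with the original action of $\Gamma_k$.

The vectors $[\mathbf c,e]$ are orthogonal to $(\cH_\rho)_{k-1}$. So let $F$ be orthogonal to all of them; we must show that $F=0$. We have $\int F\prod_i(1_{c_i}-1_{c_i'})(x_i)=0$ for every frame. By martingale convergence, $\Delta_1\cdots\Delta_kF=0$ almost everywhere, where $\Delta_i$ is the difference of the values at two points of $\tM$ in the $i$-th variable. Hence $\Delta_2\cdots\Delta_kF$ does not depend on $x_1$. By equivariance its values are fixed by $E$, and by (\ref{mean}) they vanish. Repeating this for the other variables, we get $F=0$.
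\end{proof}

\begin{proof}[Proof of Theorem \ref{main T}]
The implication 1)$\Rightarrow$2) is contained in Theorem \ref{main}, and 4)$\Rightarrow$3) is trivial.

2)$\Rightarrow$1). Suppose that $\Gamma$ does not have property (T). Take an affine isometric action of $\Gamma$ on a Hilbert space without fixed points. A partition of unity gives a continuous equivariant map $\Phi$ from $\tM$ to this space. The group $\tG$ acts continuously by affine isometries on the equivariant maps at finite $L^2$-distance from $\Phi$. Therefore $e^{-\psi}$ is a continuous positive definite function, where
$$\psi(g)=\int_M\|\Phi(g^{-1}x)-\Phi(x)\|^2d\mu(x).$$
Let $N\subset M$ be a connected open set such that $\pi_1(N)\to\Gamma$ is onto. Let $G_N\subset\tG$ be generated by the groups $G(D)$, $D\subset N$. If $\psi$ were bounded on $G_N$, this group would fix some equivariant map. By (B) that map would be almost everywhere constant on the connected preimage of $N$ in $\tM$, and its value would be fixed by $\Gamma$. So $e^{-\psi}$ takes arbitrarily small values on $G_N$. But $\mu(N)$ can be arbitrarily small, and in a direct sum of representations $\pi_\rho$ the group $G_N$ moves any given vector by $o(1)$ as $\mu(N)\to0$. Hence the cyclic representation of $e^{-\psi}$ is not such a sum.

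3)$\Rightarrow$1). Let $\rho$ be a representation of $\Gamma$ with almost invariant vectors and no nonzero fixed vectors. By (B), a function fixed by $\pi_\rho$ is constant, and hence zero. A compact subset of $\tG$ moves the points of $\tM$ by a bounded distance. So it almost fixes a function which is equal to an almost invariant vector on a bounded fundamental domain. Thus $\tG$ does not have property (T).

1)$\Rightarrow$4). Let $\mathbb F=\langle g_1,g_2\rangle$ be a free subgroup of $SL_2(\mathbb Z)$, acting on the sphere $Y=\mathbb T^2/\pm1$. The stabilizers of nonzero vectors of $\mathbb Z^2$ are cyclic. So $L^2_0(Y)$ is weakly contained in the regular representation of $\mathbb F$, and so is its tensor product with any representation. In all these tensor products
\begin{equation}\label{gap}
\|v\|\leqslant C\max_{i=1,2}\|g_iv-v\|,
\end{equation}
with an absolute constant $C$.

Let $J^*$ be an $(n-2)$-dimensional cube and $J$ a cube in its interior. By (A), $Y\times J^*$ embeds in a box $D\subset M$ so that the measure is multiplied by a constant. By (D), the action of each $g_i$ on $Y\times J$ extends to an element of $G(D)$: run an isotopy to the identity over $J^*\setminus J$. We get a homomorphism $\mathbb F\to\tG$. Take a small Euclidean cube $B$ in the flat part of $Y\times J$, with first axis along $Y$. Choose $u_1,\ldots,u_n\in G(D)$ such that $u_m$ maps $B$ isometrically onto itself and takes the first axis to the $m$-th. Choose finitely many $w\in\tG$ such that the interiors of the sets $wB$ cover $M$. Let $\Omega$ consist of all elements $(wu_m)g_i(wu_m)^{-1}$.

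Let $k\geqslant1$, $F\in\cH_\rho$ and $\theta=\max_{g\in\Omega}\|\pi_\rho(g)F-F\|$. Regard $F$ as a $\Gamma$-equivariant function of $x_1\in\tM$, with values in a Hilbert space $\cK'$ of functions of the other variables. Apply (\ref{gap}) to the component of $\pi_\rho(wu_m)^{-1}F$ in the $\mathbb F$-invariant space $L^2_0(Y)\otimes L^2(J)\otimes\cK'$. It shows that on a lift of $wB$ the function $F$ is within $C\theta$ of a function independent of the $m$-th coordinate of $B$. This holds for all $m$, so $F$ is within $nC\theta$ of a constant there.

These constants are equivariant, and they differ by $O(\theta)$ on lifts whose interiors meet. Hence each of them, for a fixed finite family of lifts, is moved by $O(\theta)$ by the generators of $\Gamma$. By property (T), on a fundamental domain $F$ is within $O(\theta)$ of a $\Gamma$-fixed constant. By (\ref{mean}), $F$ is orthogonal to such constants. Thus
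$$\|F\|^2\leqslant C'\sum_{g\in\Omega}\|\pi_\rho(g)F-F\|^2,$$
where $C'$ does not depend on $k$ and $\rho$. This inequality passes to direct sums. By Theorem \ref{main}, $\Omega$ is a Kazhdan set.
\end{proof}

\section{Appendix: splitting of homeomorphisms.}
We now prove Propositions \ref{split} and \ref{bounded}.

\begin{Lm}\label{engulf}
Let $R=[a,t]\times R'$ and $A=R[a,s]$, where $a<s<t$. Let $O$ be a connected relatively open subset of $R$ which contains $A\cap\partial R$ and satisfies $\lambda(O)>\lambda(A)$. Then $kA\subset O$ for some $k\in G(R)$. For any $\delta>0$ one can choose $k$ so that $|kx-x|<\delta$ outside a set of measure less than $2\lambda(R\setminus A)+\delta$.
\end{Lm}
\begin{proof}
Take a continuous function $u:R'\to(a,s]$, equal to $s$ on $\partial R'$ and close to $a$ outside a small neighborhood of $\partial R'$. Let $\varphi$ map each segment $[a,t]\times\{y\}$ to itself piecewise linearly, sending $s$ to $u(y)$. Then $\varphi$ fixes $\partial R$, and $\varphi A\subset A\cap O$ for a suitable $u$.

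Choose a compact connected polyhedral $n$-manifold $N$ in the interior of $O$, meeting the interior of $\varphi A$, with $\lambda(N)>\lambda(A)$. Then $0<\lambda(A)-\lambda(\varphi A\setminus N)<\lambda(N)$. So, multiplying $\lambda$ by positive constants on $N\cap\varphi A$ and on $N\setminus\varphi A$, we obtain a measure $\nu$ with $\nu(N)=\lambda(N)$ and $\nu(\varphi A)=\lambda(A)$. By (A) there is a homeomorphism $\psi$ supported in $N$ with $\psi_*\nu=\lambda$. By (A), applied to $A$ and to $R[s,t]$, there is a homeomorphism $\chi$ which fixes their boundaries and satisfies $\chi_*\lambda=\varphi^{-1}_*\nu$. Then $k=\psi\varphi\chi$ lies in $G(R)$ and $kA\subset\varphi A\cup N\subset O$.

Finally, $k$ agrees on $A\cap k^{-1}A$ with some $\sigma\in\Aut(A)$. Multiply $k$ on the right by an element of $G(A)$ close to $\sigma^{-1}$, which exists by (B). This does not change $kA$ and gives the last assertion.
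\end{proof}

\begin{Lm}\label{four}
Let $R=[a,b]\times R'$, $a<t-\eta<t+\eta<b$, and let $g\in G(R)$ satisfy
$$\lambda(gR[a,t]\setminus R[a,t])<\lambda(R[t,t+\eta]).$$
Then $g=k_2k_3k_4k_1^{-1}$ with
$$k_1\in G(R[a,t]),\quad k_2\in G(R[t,b]),\quad k_3\in G(R[a,t+\eta]),\quad k_4\in G(R[t-\eta,b]).$$
If the data vary so that $g$ runs over a null sequence and $\eta\to0$, then the four factors can be chosen to form null sequences.
\end{Lm}
\begin{proof}
Put $A=R[a,t-\eta]$ and $A'=R[t+\eta,b]$. Let $V$ and $V'$ be the parts of $R$ where $x_1<t$ and $x_1>t$. By the assumption, there are finite unions of closed cubes $C\subset V\cap g^{-1}V$ and $C'\subset V'\cap gV'$ with $\lambda(C)>\lambda(A)$ and $\lambda(C')>\lambda(A')$. Join the components of $C$ to $A\cap\partial R$ by a finite polygonal graph $T\subset V$. We get a connected compact set $Z=(A\cap\partial R)\cup C\cup T$, and $gZ\cap V'\subset gT$.

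The compact set $gT$ has dimension at most one. Since $n\geqslant3$, the set $V'\setminus gT$ is connected. This is the only place in the appendix where the dimension is used. The set $V'\setminus gT$ contains $C'$ and $A'\cap\partial R$, because their preimages under $g$ lie in $V'$. Hence they lie in a connected compact set $Z'\subset V'$ disjoint from $gZ$. Take connected open neighborhoods $O\subset V$ of $Z$ and $O'\subset V'$ of $Z'$ with $gO\cap O'=\emptyset$. Lemma \ref{engulf} gives $k_1$ and $k_2$ with $k_1A\subset O$ and $k_2A'\subset O'$. Then $h=k_2^{-1}gk_1$ satisfies $hA\cap A'=\emptyset$.

Let $\ell:R\to R[a,t+\eta]$ be a homeomorphism which changes only $x_1$, is piecewise linear in it, and is the identity on $A\cup hA$. The homeomorphism $\ell h\ell^{-1}$ of $R[a,t+\eta]$ fixes the boundary, preserves null sets and equals $h$ on $A$. By (A), composing it on the right with a homeomorphism of $R[t-\eta,t+\eta]$, we make it measure preserving. This gives $k_3\in G(R[a,t+\eta])$ equal to $h$ on $A$. Then $k_4=k_3^{-1}h$ is the identity on $A$, as required.

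In the case of a null sequence, $k_1$ and $k_2$ can be chosen null by Lemma \ref{engulf}. Then $h$ is null. The element $k_3$ equals $h$ on $A$ and the identity on $A'$, so $k_3$ and $k_4$ are null too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
For a null sequence, $\sup_s\lambda(g_jR[a,s]\setminus R[a,s])\to0$. So Lemma \ref{four} applies with numbers $\eta_j'$ tending to zero slowly enough. The factors $k_1$ and $k_2$ are of the required form. The factors $k_3$ form a null sequence in the groups $G(R[a,t+\eta_j'])$. Apply the lemma to them in these boxes, with $t-\eta_j''$ and $\eta_j''$ in place of $t$ and $\eta$, where $\eta_j''\to0$ slowly enough. We obtain four null sequences, each in $G(R[a,t])$ or in $G(R[t-2\eta_j'',t+\eta_j'])$. The factors $k_4$ are treated symmetrically.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Let $R_1=R[a,t']$ and $R_2=R[t,b]$, where $a<t<t'<b$. It suffices to prove that the elements of $G(R)$ have bounded length with respect to $G(R_1)\cup G(R_2)$, and then to iterate.

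An involution in $\Aut(R)$ is a product of an element of $\Aut(R_1)$, an element of $\Aut(R_2)$, and an exchange of a subset of $R_1\setminus R_2$ with a subset of $R_2\setminus R_1$. The exchange is a product of boundedly many exchanges of sets of measure at most $\lambda(R_1\cap R_2)$. Each of these is conjugate, by an element of $\Aut(R_1)$, to an element of $\Aut(R_2)$. Periodic automorphisms are dense, and each is a product of two involutions. Together with (B), this gives $r_0$ such that the products of $r_0$ elements of $G(R_1)\cup G(R_2)$ are dense in $\Aut(R)$.

Hence any sequence in $G(R)$ can be written as $g_j=u_jv_j$, where $u_j$ has length at most $r_0$ and $(v_j)$ is null. By Proposition \ref{split}, $v_j$ has length at most ten for large $j$. So there is no sequence whose lengths tend to infinity.
\end{proof}

\end{document}
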